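# Multigraphs jump below density 3, and have finite extremal patterns exactly up to multiplicity 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems of Brown, Erdős and Simonovits on multigraphs with edge multiplicity at most $q$. First, every $\alpha\in[0,3)$ is a jump, for every $q$. This proves the jumping constant conjecture in its last open case, $q=3$, and shows that $3$ is the least non-jump for each $q\ge4$. Second, for $q\le4$ every forbidden family has an asymptotically extremal sequence of blow-ups of one finite matrix, and so has rational Turán density. This fails for every $q\ge5$, where a finite family has density $(73-\sqrt5)/22$.

## 1. Introduction

A *$q$-multigraph* $G$ is a symmetric matrix $A_G$ with zero diagonal and entries in $\{0,\dots,q\}$. Multigraphs are finite unless stated otherwise, and subgraphs need not be induced. Let $\mathcal F$ be a possibly infinite family of $q$-multigraphs, each with at least one edge. Let $\operatorname{ex}(n,\mathcal F)$ be the largest number of edges, counted with multiplicity, in an $\mathcal F$-free $q$-multigraph on $n$ vertices. By averaging, $\operatorname{ex}(n,\mathcal F)/\binom n2$ is non-increasing. Its limit $\tau(\mathcal F)$ is the *Turán density*, and $\mathcal T_q$ denotes the set of all these densities.

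A number $\alpha\in[0,q)$ is a *jump* for $q$ if $(\alpha,\alpha+c)\cap\mathcal T_q=\emptyset$ for some $c>0$.

A *pattern* is a finite symmetric matrix $P$ with entries in $\{0,\dots,q\}$, whose diagonal may be nonzero. A multigraph $G$ is a *blow-up* of $P$ if there is a map $\phi$ with $A_G(u,v)=P(\phi(u),\phi(v))$ for all $u\ne v$. Put
$$\lambda(P)=\max\Big\{x^{\mathsf T}Px:\ x\ge0,\ \sum_i x_i=1\Big\}.$$
We regard multigraphs as patterns. A pattern is *admissible* for $\mathcal F$ if all its blow-ups are $\mathcal F$-free. In that case $\lambda(P)\le\tau(\mathcal F)$, and we call $P$ *extremal* if equality holds.

The work of Brown, Erdős and Simonovits [1, 2, 3] led to two conjectured extensions of the Erdős–Stone–Simonovits theorem; see also [4, 5].

* **Jump conjecture.** Every $\alpha\in[0,q)$ is a jump. Equivalently, $\mathcal T_q$ is well-ordered.
* **Structure conjecture.** Every family has an extremal pattern.

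### Previous results

Both statements hold for $q=1$ by the Erdős–Stone–Simonovits theorem. They hold for $q=2$ by Brown, Erdős and Simonovits [1, 3]; see also Sidorenko [14].

Rödl and Sidorenko [13] disproved the jump conjecture for all $q\ge4$, leaving only $q=3$. The best result in that case is due to Horn, La Fleur and Rödl [9], who proved that every $\alpha\in[0,2)$ is a jump for all $q\ge3$.

For the structure conjecture, Brown and Simonovits [4] showed that admissible patterns approximate $\tau(\mathcal F)$ arbitrarily well. To my knowledge, the conjecture itself was open for every $q\ge3$.

### New results

**Theorem 1.** For every $q\ge3$, every $\alpha\in[0,3)$ is a jump. In particular, the jump conjecture holds for $q=3$.

The range is best possible, since $3$ is a non-jump for $q\ge4$ by [13]. We recall a proof in Section 7.

**Theorem 2.** If $q\le4$, or if $q$ is arbitrary and $\tau(\mathcal F)<3$, then $\mathcal F$ has an extremal pattern. In particular, $\tau(\mathcal F)$ is rational.

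**Theorem 3.** For every $q\ge5$ there is a finite family with Turán density $(73-\sqrt5)/22$. This family has no extremal pattern. Moreover, $\mathcal T_q$ has the cardinality of the continuum.

Thus the jump conjecture holds exactly for $q\le3$, and the structure conjecture holds exactly for $q\le4$. Section 8 deduces a compactness theorem, an algorithm, and the corresponding structure results for digraphs and graph systems.

### Method

The strategy resembles, in outline, the work of Im, Kim, Lee and Seo [10] on rainbow Turán densities of trees. They pass to a compact limit space and sort the points of an extremal limit object into finitely many types. This gives a finite step structure and a finite optimization problem. Their types are defined by rooted subtrees, so they need the forbidden graph to be a tree.

To treat arbitrary families, we take the limit in a Hilbert space and obtain the types from its geometry. Proposition 4.3 writes the limit as a step kernel with finitely many types plus a Gram kernel of roots. The root part is controlled by the classification of root lattices, in the spirit of Cameron, Goethals, Seidel and Shult [6].

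Throughout, $J$ is the all-ones matrix and PSD means positive semidefinite. An infinite matrix is PSD if all its finite principal submatrices are.

## 2. Lagrangians

A multigraph is *dense* if every proper induced subgraph has smaller $\lambda$. It is *complete* if every pair of distinct vertices has positive multiplicity. The following facts are standard; compare [4, 14].

**Lemma 2.1.**

(a) $\tau(\mathcal F)$ is the supremum of $\lambda(G)$ over dense admissible multigraphs $G$.

(b) If $G$ is dense and $x$ attains $\lambda(G)$, then $A_Gx=\lambda(G)\mathbf 1$. Moreover, $\lambda(G)J-A_G$ is PSD and $G$ is complete.

(c) For every pattern $P$, the number $\lambda(P)$ is rational and computable.

*Proof.* (a) We may assume $\tau=\tau(\mathcal F)>0$. Fix $k\ge 2$ and $0<\varepsilon<\tau$. In an extremal $n$-vertex multigraph, at least an $\varepsilon/q$ fraction of the $k$-sets span at least $(\tau-\varepsilon)\binom k2$ edges. So some $k$-vertex multigraph $G$ with at least this many edges has $\Omega(n^k)$ copies, for infinitely many $n$.

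By Erdős's theorem [8], a $k$-partite $k$-uniform hypergraph with $n$ vertices and $\Omega(n^k)$ edges contains complete $k$-partite subgraphs whose parts grow with $n$. Hence every blow-up of $G$ occurs in an $\mathcal F$-free multigraph, and $G$ is admissible. Uniform weights give $\lambda(G)\ge(\tau-\varepsilon)(1-1/k)$. Now pass to a minimal induced subgraph with the same $\lambda$.

(b) Write $A=A_G$ and $\lambda=\lambda(G)$. Density gives $x>0$. The optimality conditions then give $Ax=\lambda\mathbf 1$, and $z^{\mathsf T}Az\le0$ for $z\perp\mathbf 1$. Every vector has the form $y=tx+z$ with $z\perp\mathbf 1$, and
$$y^{\mathsf T}(\lambda J-A)y=-z^{\mathsf T}Az\ge0.$$
If $A(u,v)=0$ with $u\ne v$, then moving all the weight of $u$ to $v$ preserves $x^{\mathsf T}Ax$. This contradicts density.

(c) Let $x$ be optimal, with support $S$. The rational linear system $P[S]y=\beta\mathbf 1$, $\sum y_i=1$ has the solution $(x,\lambda(P))$, so it has a rational solution. Every solution satisfies $\beta=x^{\mathsf T}P[S]y=\lambda(P)$. To compute $\lambda(P)$, maximize $\beta$ over all $S$ and all solutions with $y\ge0$. ∎

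## 3. Root sets

A *root set* is a subset $R$ of a real Hilbert space in which all inner products are integers and $|r|^2\le2$ for all $r\in R$. Its *components* are the connected components of the non-orthogonality graph on $R\setminus\{0\}$. The *rank* of a set is the dimension of its span. A root set of finite rank is finite, because it is bounded and its points are at distance at least $1$ from each other.

We use Witt's classification [7, Chapter 4]: an irreducible positive definite integral lattice generated by vectors of squared length $2$ is one of $A_n\subset\mathbb Z^{n+1}$, $D_n\subset\mathbb Z^n$, $E_6$, $E_7$, $E_8$.

**Lemma 3.1.** Let $C$ be a component of rank greater than $8$, possibly infinite. Preserving inner products, we can identify $C$ with a set of vectors of the forms $\pm e_a$ and $\pm e_a\pm e_b$ ($a\ne b$) in some $\ell^2(I)$, so that the following hold.

(i) If $a\in I$ and $h\le|I|$ is a positive integer, then $e_a$ is at distance $h^{-1/2}$ from the span of some $h-1$ vectors of $C$.

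(ii) If $p\in\ell^2(I)$ has integer inner products with $C$, then all coordinates of $p$ have the same distance $\theta$ from $\mathbb Z$.

In particular, if $C$ has infinite rank, then its closed span is $\ell^2(I)$, and every $p$ as in (ii) has finite support.

*Proof.* First let $C$ be finite. If it contains no unit vector, apply Witt's classification. Otherwise the unit vectors of the lattice generated by $C$ span an orthogonal summand $\mathbb Z^m$. Every vector of squared length at most $2$ lies in this summand or in its complement. Connectedness gives $C\subset\mathbb Z^m$.

If $C$ is infinite, give each $r\in C$ exactly $|r|^2$ slots, one for each nonzero coordinate. A representation is specified by a sign for each slot and an equivalence relation on the slots, whose classes are the coordinates. Each requirement involves finitely many of these binary choices. Every finite subset of $C$ lies in a finite connected subset of rank greater than $8$, so a representation exists by compactness.

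Discard unused coordinates, and join $a,b\in I$ if some vector of $C$ has support $\{a,b\}$. This graph is connected because $C$ is. For (i), take a subtree with $h$ vertices containing $a$, and one vector of $C$ for each of its edges. These vectors span a hyperplane in $\mathbb R^h$ with a $\pm1$ normal vector. For (ii), adjacent coordinates satisfy $p_a\equiv\pm p_b\pmod1$. If $I$ is infinite, square-summability forces $\theta=0$ and then finite support. ∎

For constant diagonal $2$, the next lemma is known with $L=10$ [12, 15]; see [11] for further results of this kind. We prove the version we need.

**Lemma 3.2.** Let $L=16000$. Let $M$ be a finite symmetric integer matrix with diagonal entries at most $2$. If every principal submatrix of order at most $L$ is PSD, then $M$ is PSD.

*Proof.* Take a counterexample of least order $n>L$. All its proper principal submatrices are PSD, so the graph of its nonzero off-diagonal entries is connected. Delete two leaves $u,v$ of a spanning tree. The remaining index set $N$ is connected.

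The matrix $M[N]$ is positive definite. Indeed, a nonzero null vector $z$, extended by zeros, would be a null vector of the PSD matrices $M[N\cup\{u\}]$ and $M[N\cup\{v\}]$, and hence of $M$. Adding a multiple of $z$ to a vector $y$ with $y^{\mathsf T}My<0$ would then make a coordinate vanish, contradicting minimality.

So $M[N]$ is the Gram matrix of a connected root set $\{r_i:i\in N\}$ of rank $n-2$. Represent it in $\mathbb R^I$ by Lemma 3.1; then $|I|\ge n-2$. Since $M[N\cup\{u\}]$ is PSD, there is $p\in\mathbb R^I$ with $|p|^2\le2$ and $\langle p,r_i\rangle=M(u,i)$ for all $i\in N$. In Lemma 3.1(ii) we have $|I|\theta^2\le2$, so $\theta<1/2$.

Round $p$ to the nearest integer vector $p_u$. The integer $\langle p-p_u,r_i\rangle$ has absolute value at most $2\theta<1$, so $\langle p_u,r_i\rangle=M(u,i)$. Rounding at most doubles the absolute value of a coordinate, so $\|p_u\|_1\le|p_u|^2\le8$. Define $p_v$ in the same way. Then
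$$M=\operatorname{Gram}\big(p_u,p_v,(r_i)_{i\in N}\big)+(S\oplus0),$$
where $S$ is a symmetric integer $2\times2$ matrix of trace at most $4$. To reach a contradiction, it suffices to show that $S$ is PSD.

Apply Lemma 3.1(i) with $h=1000$ to the at most $16$ coordinates in the supports of $p_u$ and $p_v$. We obtain $N_0\subset N$ with $|N_0|\le16\cdot999$ such that the components $d_u,d_v$ of $p_u,p_v$ orthogonal to $\{r_i:i\in N_0\}$ have squared length at most $64/1000$. The matrix $M[N_0\cup\{u,v\}]$ is PSD, so
$$(\xi,\eta)S(\xi,\eta)^{\mathsf T}+|\xi d_u+\eta d_v|^2\ge0\qquad\text{for all }\xi,\eta\in\mathbb R.$$
Thus both eigenvalues of $S$ lie in $[-0.128,\,4.128]$. If one were negative, then $|\det S|<1$, so $\det S=0$. The integer $\operatorname{tr}S$ would then lie in $[-0.128,0)$, which is impossible. ∎

**Lemma 3.3.** Let $(r_i)$ be a countable family of vectors from a root set, with repetitions allowed. Suppose that $x_i>0$, $\sum x_i<\infty$ and $\sum x_ir_i=0$. Then each $r_j$ is a finite linear combination of the $r_i$ with $i\ne j$.

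*Proof.* We may assume $r_j\ne0$. By projecting, we may assume that all the $r_i$ lie in one component. If it has finite rank, then the span of the other vectors is closed, and the claim follows.

Otherwise use the coordinates of Lemma 3.1. If the claim fails, some linear functional $\varphi$ on the finitely supported vectors vanishes at $r_i$ exactly when $i\ne j$. Define a bounded functional $\psi$ on $\ell^1(I)$ by $\psi(e_a)=\arctan\varphi(e_a)$. Since $\arctan$ is odd and injective, $\psi$ and $\varphi$ vanish on the same vectors of the forms $\pm e_a$ and $\pm e_a\pm e_b$. The series $\sum x_ir_i$ converges to $0$ in $\ell^1(I)$. Applying $\psi$ gives $x_j\psi(r_j)=0$, a contradiction. ∎

## 4. The limit space and its types

Fix $\alpha\ge0$. An *$\alpha$-configuration* is a weakly compact subset $K$ of a real Hilbert space $H$ such that
$$P(w,w'):=\alpha-\langle w,w'\rangle\in\{0,\dots,q\}\qquad\text{for all }w,w'\in K.$$
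We give $K$ the weak topology. Each function $P(\cdot,u)$ is continuous and takes finitely many values, so it is locally constant. Also,
$$|w-u|^2=2P(w,u)-P(w,w)-P(u,u)\in\mathbb Z.\tag{1}$$

Let $\Gamma$ be a possibly infinite $q$-multigraph with $\alpha J-A_\Gamma$ PSD. Choose vectors $w_v$ with $\langle w_u,w_v\rangle=\alpha-A_\Gamma(u,v)$. Let $H$ be their closed span, and let $K(\Gamma)$ be the weak closure of $\{w_v\}$.

**Lemma 4.1.** $K(\Gamma)$ is an $\alpha$-configuration. For finite $S\subset K(\Gamma)$, every blow-up of the pattern $P[S]$ is a blow-up of a finite induced subgraph of $\Gamma$.

*Proof.* The set is bounded and weakly closed, so it is weakly compact. The condition on inner products passes to the closure one variable at a time.

A blow-up of $P[S]$ is given by a list $u_1,\dots,u_n$ of points of $S$. The set
$$\{w\in K(\Gamma):P(w,u_j)=P(u_i,u_j)\text{ for all }j\ne i\}$$
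is a neighbourhood of $u_i$, so it contains some $w_{v_i}$. Replace $u_i$ by $w_{v_i}$. Do this for $i=1,\dots,n$ in turn, always using the current list. No off-diagonal value changes, so $A_\Gamma(v_i,v_j)$ is the required multiplicity for all $i\ne j$. ∎

Call $K$ *tame* if there is a finite $T\subset K$ such that every $w\in K$ satisfies $|w-t|^2\le2$ for some $t\in T$.

**Lemma 4.2.** If $P(u,u)\le2$ for all $u\in K$, then $K$ is tame. In particular, every $\alpha$-configuration with $\alpha<3$ is tame.

*Proof.* The set $\{w:P(w,u)=P(u,u)\}$ is an open neighbourhood of $u$. On this set, (1) gives $|w-u|^2=P(u,u)-P(w,w)\le2$. Take a finite subcover. For the last statement, $P(u,u)$ is an integer not exceeding $\alpha$. ∎

**Proposition 4.3 (finitely many types).** If $K$ is tame, there is a finite-dimensional subspace $E\subset H$ with the following property. Write $w=z(w)+r(w)$ with $z(w)\in E$ and $r(w)\perp E$. Then $z$ takes finitely many values on $K$, and $\{r(w):w\in K\}$ is a root set.

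*Proof.* Choose $t(w)\in T$ with $|w-t(w)|^2\le2$. Then $R=\{w-t(w):w\in K\}$ is a root set, and its inner products with $T$ are integers. We have
$$H=R^\perp\oplus\bigoplus_C H_C,$$
where $C$ runs over the components of $R$ and $H_C$ is the closed span of $C$.

If $t\in T$ is not orthogonal to $C$, then its projection to $H_C$ has squared length at least $1/2$. So all but finitely many components are orthogonal to $T$. For $C$ of infinite rank, Lemma 3.1 gives an orthonormal basis $(e_a)$ of $H_C$, and all but finitely many of these $e_a$ are orthogonal to $T$.

Let $E$ be spanned by:

* the projections of $T$ to $R^\perp$;
* the finite-rank components that are not orthogonal to $T$;
* those basis vectors $e_a$ of infinite-rank components that are not orthogonal to $T$.

Then $E$ is finite-dimensional and contains $T$. So $r(w)$ is the projection of $w-t(w)$ to $E^\perp$. This projection either fixes or annihilates each finite-rank component, and it deletes some coordinates in each infinite-rank component. The image of $R$ is therefore a root set.

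The projection of $R$ to $E$ is finite, since only finitely many finite components and finitely many coordinates are involved. As $z(w)-t(w)$ lies in this projection, $z$ takes finitely many values. ∎

## 5. Proof of Theorem 1

**Theorem 5.1.** For every $q$ and every $\alpha\in[0,3)$ there is $k$ with the following property. If $G$ is a $q$-multigraph and every principal submatrix of $\alpha J-A_G$ of order at most $k$ is PSD, then $\alpha J-A_G$ is PSD. For rational $\alpha$, such a $k$ can be computed from $q$ and $\alpha$.

*Proof.* Let $\Gamma$ be a nonempty, possibly infinite $q$-multigraph. A *certificate of size $b$* consists of vertices $y_1,\dots,y_b$, a set $\Sigma\subset\{0,\dots,q\}^b$, and a PSD matrix $Z$ indexed by $\Sigma$ with entries in $(\alpha+\mathbb Z)\cap[-\alpha,\alpha]$. We require two things:

* every profile $\sigma(v)=(A_\Gamma(v,y_i))_{i\le b}$ belongs to $\Sigma$;
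* the integer matrix $M(u,v)=\alpha-A_\Gamma(u,v)-Z(\sigma(u),\sigma(v))$ has diagonal at most $2$ and is PSD on every set of at most $L$ vertices.

If a finite $G$ has a certificate, then $M$ is PSD by Lemma 3.2. Hence $\alpha J-A_G$ is PSD, being the sum of two PSD matrices.

Conversely, suppose that $\Gamma$ is possibly infinite and $\alpha J-A_\Gamma$ is PSD. We show that $\Gamma$ has a certificate. By Lemma 4.2, Proposition 4.3 applies to $K(\Gamma)$. Choose $\eta>0$ so that distinct values of $z$ are more than $2\sqrt\alpha\,\eta$ apart. Since $E$ is finite-dimensional, there are vertices $y_1,\dots,y_b$ such that every unit vector of $E$ is within $\eta$ of the span of the $w_{y_i}$.

If $\sigma(u)=\sigma(v)$, then $w_u-w_v$ is orthogonal to every $w_{y_i}$. It follows that
$$|z(w_u)-z(w_v)|\le\eta\,|w_u-w_v|\le2\sqrt\alpha\,\eta.$$
Thus $z(w_v)$ depends only on $\sigma(v)$. Let $\Sigma$ be the set of profiles that occur, and let $Z$ be the Gram matrix of the corresponding values of $z$. Then $M$ is the Gram matrix of the vectors $r(w_v)$, which lie in a root set. This is a certificate.

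Now use the first-order language with one binary relation for each multiplicity. For fixed $b$ there are finitely many pairs $(\Sigma,Z)$. So "there is a certificate of size $b$" is a first-order sentence $\Phi_b$. Likewise, "$\alpha J-A$ is PSD on every set of at most $k$ vertices" is a first-order sentence $\Psi_k$.

We have shown that no $q$-multigraph, finite or infinite, satisfies all the $\Psi_k$ and all the $\neg\Phi_b$. By the compactness theorem, there are $k$ and $b$ such that
$$\Psi_k\ \Rightarrow\ \Phi_1\vee\dots\vee\Phi_b\tag{2}$$
holds in every $q$-multigraph. This $k$ has the required property.

For rational $\alpha$, these sentences can be written down effectively. By Gödel's completeness theorem, enumerating formal proofs from the axioms for $q$-multigraphs eventually produces an instance of (2). ∎

*Proof of Theorem 1.* Take $k$ from Theorem 5.1. Let $\mathcal B$ be the finite set of $q$-multigraphs $F$ on at most $k$ vertices for which $\alpha J-A_F$ is not PSD. Choose $c>0$ so small that $(\alpha+c)J-A_F$ is not PSD for any $F\in\mathcal B$.

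Let $G$ be dense with $\lambda(G)\le\alpha+c$. By Lemma 2.1(b), $(\alpha+c)J-A_G$ is PSD, so no induced subgraph of $G$ lies in $\mathcal B$. By Theorem 5.1, $\alpha J-A_G$ is PSD, and therefore $\lambda(G)\le\alpha$. Lemma 2.1(a) now gives, for every family $\mathcal F$,
$$\tau(\mathcal F)\le\alpha+c\quad\Longrightarrow\quad\tau(\mathcal F)\le\alpha.\tag{3}$$
So $\alpha$ is a jump. ∎

For rational $\alpha$, this proof also computes a rational $c=c(q,\alpha)>0$ satisfying (3).

## 6. Proof of Theorem 2

Put $\alpha=\tau(\mathcal F)$. If $\mathcal F$ is empty, the $1\times1$ pattern $(q)$ is extremal. Otherwise, in an $\mathcal F$-free multigraph the pairs of multiplicity $q$ form a graph of bounded clique number. Turán's theorem then gives $\alpha<q$. So we may assume that either $\alpha<3$, or $q=4$ and $\alpha<4$.

### Step 1: an extremal limit object

Take dense admissible multigraphs $G_n$ with $\lambda(G_n)\to\alpha$. Since $\lambda(G_n)\le\alpha$, each matrix $\alpha J-A_{G_n}$ is PSD. For every $m$, sampling independently from an optimal weighting gives vertices $v^n_{m,1},\dots,v^n_{m,m}$, not necessarily distinct, with
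$$\sum_{i,j}A_{G_n}(v^n_{m,i},v^n_{m,j})\ge m(m-1)\lambda(G_n).$$
Pass to a subsequence along which each $A_{G_n}(v^n_{m,i},v^n_{m',j})$ is eventually constant. The limits define a countable multigraph $\Gamma$ on the pairs $(m,i)$.

Every finite induced subgraph of $\Gamma$ is a blow-up of some $G_n$. So these subgraphs are admissible, and $\alpha J-A_\Gamma$ is PSD. Moreover,
$$\Big|\frac1m\sum_{i=1}^m w_{(m,i)}\Big|^2\le\frac\alpha m.\tag{4}$$

Let $K=K(\Gamma)$. The space $H$ is separable, so $K$ is compact and metrizable. By (1), distinct points of $K$ are at norm distance at least $1$, so $K$ is countable.

Call a probability measure $x$ on $K$ *balanced* if $\sum_w x_ww=0$. By (4), any weak-* limit point of the empirical measures of the lists $(w_{(m,i)})_{i\le m}$ is balanced.

It suffices to find a balanced measure $x$ with finite support $S$. Indeed, $P[S]$ is then admissible by Lemma 4.1, and
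$$x^{\mathsf T}P[S]x=\alpha-\Big|\sum_w x_ww\Big|^2=\alpha.$$
Rationality then follows from Lemma 2.1(c).

### Step 2: a tame configuration $K'\subset K$ carries a balanced measure

If $\alpha<3$, take $K'=K$. Now let $q=4$ and $\mu=4-\alpha>0$, and let $x$ be balanced. Adjoin a vector $o\perp H$ with $|o|^2=\mu$, and put $\hat w=w+o$. Then
$$\langle\hat w,\hat w'\rangle=4-P(w,w')\in\mathbb Z_{\ge0},\qquad\langle\hat w,o\rangle=\mu,\qquad\sum_w x_w\hat w=o.$$

We have $P(w,w)\le3$ on $K$. Let $U=\{u\in K:P(u,u)=3\}$. The vectors $\hat u$ with $u\in U$ are distinct unit vectors with nonnegative integer inner products, so they are orthonormal. Bessel's inequality applied to $o$ shows that $U$ is finite. Let
$$K_0=\{w\in K:\hat w\perp\hat u\text{ for all }u\in U\}.$$
This set is closed and disjoint from $U$, so it is tame by Lemma 4.2. Hence $K'=K_0\cup U$ is tame.

Let $\Pi$ be the orthogonal projection onto $\{\hat u:u\in U\}^\perp$. Then
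$$\Pi o=o-\mu\sum_{u\in U}\hat u=c_0+c_1,\qquad\text{where}\quad c_0=\sum_{w\in K_0}x_w\hat w,\quad c_1=\sum_{w\notin K_0}x_w\Pi\hat w.$$
For $w\notin K_0$ we have
$$\langle\Pi o,\Pi\hat w\rangle=\mu\Big(1-\sum_{u\in U}\langle\hat u,\hat w\rangle\Big)\le0
\qquad\text{and}\qquad
\langle c_0,\Pi\hat w\rangle=\langle c_0,\hat w\rangle\ge0.$$
So $\langle c_1,\Pi\hat w\rangle\le0$. Multiplying by $x_w$ and summing over $w\notin K_0$ gives $|c_1|^2\le0$. Therefore
$$o=\mu\sum_{u\in U}\hat u+\sum_{w\in K_0}x_w\hat w.$$
Comparing components along $o$ shows that the coefficients sum to $1$. Comparing components in $H$ shows that they form a balanced measure on $K'$.

### Step 3: finite support

The balanced measures on $K'$ form a nonempty, convex, weak-* compact set. By the Krein–Milman theorem it has an extreme point $x$. Let $S=\{w:x_w>0\}$. There is no finite affine dependence among the points of $S$, since we could add a small multiple of it to $x$ with either sign.

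Apply Proposition 4.3 to $K'$. Let $D$ be the space of finitely supported $y\in\mathbb R^S$ with $\sum y_wr(w)=0$. By affine independence, the map
$$D\to\mathbb R\oplus E,\qquad y\mapsto\Big(\sum y_w,\ \sum y_wz(w)\Big)$$
is injective. So $D$ is finite-dimensional.

On the other hand, $\sum_{w\in S}x_wr(w)=0$. By Lemma 3.3, each $w\in S$ lies in the support of some element of $D$. Thus $S$ is the union of the supports of a finite basis of $D$, and so $S$ is finite. ∎

## 7. Proof of Theorem 3

We may assume $q=5$, since for larger $q$ we can also forbid a pair of multiplicity $6$.

For a possibly infinite multigraph $\Gamma$, let $\mathcal F(\Gamma)$ be the family of finite complete multigraphs not contained in $\Gamma$. A complete subgraph of a blow-up of a multigraph uses each class at most once. So all finite subgraphs of $\Gamma$ are admissible for $\mathcal F(\Gamma)$. Conversely, a dense admissible multigraph is complete, and is therefore contained in $\Gamma$. By Lemma 2.1(a),
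$$\tau(\mathcal F(\Gamma))=\sup\{\lambda(G):G\subset\Gamma\text{ finite}\}.\tag{5}$$

### The construction

For $X\subset\{1,2,\dots\}$, let $B_X$ be the infinite path $v_1v_2\dots$ with a pendant leaf $\ell_i$ attached to $v_i$ for each $i\in X$. Define $\Gamma_X$ on $V(B_X)\cup\{s\}$ as follows.

* Edges of $B_X$ have multiplicity $4$. Other pairs in $V(B_X)$ have multiplicity $3$.
* The pair $sv_1$ has multiplicity $5$. Other pairs containing $s$ have multiplicity $4$.

Put $d_i=8/3$ for $i\in X$, and $d_i=3$ otherwise. The maps $t\mapsto1/(3-t)$ and $t\mapsto1/(8/3-t)$ are contractions of $[1/3,1/2]$. So there is a unique sequence $g_i\in[1/3,1/2]$ with
$$g_i=\frac1{d_i-g_{i+1}}.$$
The two maps are injective and have disjoint images, $[3/8,2/5]$ and $[3/7,6/13]$. Hence $g:=g_1$ determines $X$.

Let $Q=3I-A_{B_X}$. This is a bounded PSD operator on $\ell^2$, since $B_X$ has maximum degree at most $3$. Define $f(v_i)=g_1\cdots g_i$ and $f(\ell_i)=f(v_i)/3$. The recurrence gives $Qf=e_{v_1}$. Also $f(v_1)=g$ and $\sum f\le4/3$.

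Consider a finitely supported probability vector $x$ with weight $a$ on $s$ and restriction $y$ to $B_X$. Then
$$\begin{aligned}
x^{\mathsf T}A_{\Gamma_X}x&=3+2a-5a^2+2a\,y(v_1)-\langle y,Qy\rangle\\
&=3+2a-(5-g)a^2-\langle y-af,\,Q(y-af)\rangle.
\end{aligned}\tag{6}$$
This is at most $3+1/(5-g)$.

To approach this bound, take $a=1/(5-g)\le2/9$, so that $a\sum f<1-a$. Let $y$ be a long truncation of $af$, plus the remaining mass spread uniformly over many vertices. Then $y-af$ is arbitrarily small in $\ell^2$. By (5),
$$\tau(\mathcal F(\Gamma_X))=3+\frac1{5-g}.$$
Distinct sets $X$ give distinct values, so $\mathcal T_5$ has the cardinality of the continuum.

### A finite family

Take $X=\emptyset$. Then $g=(3-\sqrt5)/2$, and the density is
$$\Lambda=\frac{73-\sqrt5}{22}>\frac{16}5.$$
Let $\mathcal F$ consist of the members of $\mathcal F(\Gamma_\emptyset)$ with at most $9$ vertices. Clearly $\tau(\mathcal F)\ge\Lambda$. By Lemma 2.1(a), it remains to show that every dense $\mathcal F$-free $G$ has $\lambda(G)\le\Lambda$.

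Since $G$ is complete, each of its induced subgraphs on at most $9$ vertices embeds in $\Gamma_\emptyset$. So we may assume that $G$ has $n\ge10$ vertices. It also follows that at most one pair has multiplicity $5$. Let $B$ be the graph of pairs of multiplicity at least $4$, and let $x$ attain $\lambda(G)$.

*Case 1: $B$ has maximum degree at most $3$.* Every row sum of $A_G$ is at most $3(n-1)+3+1=3n+1$. By Lemma 2.1(b), $n\lambda(G)=\mathbf 1^{\mathsf T}A_Gx\le3n+1$. So $\lambda(G)\le3.1<\Lambda$.

*Case 2: some vertex $s'$ has four neighbours in $B$.* In $\Gamma_\emptyset$, only $s$ lies in four pairs of multiplicity at least $4$. So every embedding of a set containing $s'$ and these four neighbours sends $s'$ to $s$. Adding at most four further vertices to this set shows that:

* $B-s'$ has maximum degree at most $2$;
* a pair of multiplicity $5$, if there is one, has the form $s'v$, where $v$ has degree at most $1$ in $B-s'$.

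Let $a=x_{s'}$, let $y$ be the rest of $x$, and put $Q'=3I-A_{B-s'}$. The matrix $Q'$ is PSD on each component of $B-s'$. If no pair has multiplicity $5$, then
$$\lambda(G)\le3+2a-5a^2-\langle y,Q'y\rangle\le16/5<\Lambda.$$
Otherwise the component of $v$ in $B-s'$ is a path starting at $v$. Identify it with an initial segment of $v_1v_2\dots$, and let $y'$ be the restriction of $y$ to it. Completing the square as in (6) gives
$$\lambda(G)\le3+2a-5a^2+2a\,y'(v_1)-\langle y',Qy'\rangle\le3+2a-(5-g)a^2\le\Lambda.$$

Hence $\tau(\mathcal F)=\Lambda$. This number is irrational, so $\mathcal F$ has no extremal pattern by Lemma 2.1(c). ∎

**Remark (sharpness of Theorem 1).** For completeness, here is a proof of the result of [13] that $3$ is a non-jump for $q\ge4$. Let $B$ be a connected cubic graph of girth greater than $m$, with one pendant vertex attached. Put $A_G=3(J-I)+A_B$. The spectral radius of $B$ exceeds $3$, so $\lambda(G)>3$.

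Every forest in $B$ has spectral radius at most $3$. To see this, root each tree, at the vertex of degree $4$ if it is present, and use the positive test vector $2^{-\text{depth}}$. So a dense induced subgraph attaining $\lambda(G)$ has $n>m$ vertices. The row-sum argument of Case 1 gives $\lambda(G)<3+1/m$. Finally, $\lambda(G)\in\mathcal T_q$ by (5).

## 8. Consequences

The first corollary applies to every nonempty family when $q=3$. For $q=2$, these conclusions are due to Brown, Erdős and Simonovits [3].

**Corollary 8.1.** If $\tau(\mathcal F)<3$, then some finite subfamily of $\mathcal F$ has the same Turán density. There is an algorithm which, given $q$ and a finite $\mathcal F$ with $\tau(\mathcal F)<3$, returns $\tau(\mathcal F)$ and an extremal pattern.

*Proof.* Let $\mathcal F_n$ consist of the members with at most $n$ vertices. Then
$$\tau(\mathcal F)\le\tau(\mathcal F_n)\le\operatorname{ex}(n,\mathcal F)\Big/\binom n2\longrightarrow\tau(\mathcal F).$$
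By (3), $\tau(\mathcal F_n)=\tau(\mathcal F)$ for large $n$.

For finite $\mathcal F$, admissibility is decidable: inspect the blow-up whose classes have the order of the largest member of $\mathcal F$. Search for an integer $n\ge2$ and an admissible $P$ with $\lambda(P)<3$ such that
$$\operatorname{ex}(n,\mathcal F)\Big/\binom n2\le\lambda(P)+c(q,\lambda(P)).$$
Theorem 2 guarantees that the search ends, and (3) shows that the pattern found is extremal. ∎

Finally, consider digraphs with at most $p$ arcs in each direction between any two vertices. Consider also the graph systems $(G_1,\dots,G_q)$ of [10], now measured by $\sum_i|E(G_i)|$ and with any family of edge-coloured multigraphs forbidden.

Call a sequence of such objects a *step sequence* if it has the following form. The vertices of each object are linearly ordered and divided into a fixed number of intervals. One fixed rule determines the arcs, or the colours, on each pair $u<v$ from the intervals containing $u$ and $v$.

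**Corollary 8.2.** Every forbidden family has an asymptotically extremal step sequence if and only if $p\le2$ in the case of digraphs, and if and only if $q\le4$ in the case of graph systems.

*Proof.* Each object has an underlying $q$-multigraph, with $q=2p$ for digraphs. Given a forbidden family $\mathcal H$, let $\mathcal F$ consist of the multigraphs that underlie no $\mathcal H$-free object. Being $\mathcal H$-free is preserved by deleting vertices and edges. So a multigraph is $\mathcal F$-free exactly when it underlies an $\mathcal H$-free object.

If $q\le4$, take an extremal pattern for $\mathcal F$. Each of its blow-ups underlies an $\mathcal H$-free object. By Ramsey's theorem and its bipartite version, these objects contain arbitrarily large subsets of the classes on which one rule determines all pairs. There are finitely many rules, so one of them occurs for all sizes. This rule gives the required step sequence.

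If $q\ge5$, forbid all orientations, or all colourings, of the members of the finite family in Theorem 3. Suppose there were an asymptotically extremal step sequence. Pass to a subsequence in which each interval either stays bounded or grows without bound, and discard the bounded ones. The remaining intervals give an extremal pattern, contradicting Theorem 3. ∎
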